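# Scaling limits of bridges in symmetric spaces and buildings of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Brownian bridge of duration $T$ in a symmetric space of noncompact type and arbitrary rank. We prove that its range, with distances divided by $\sqrt T$, converges in the Gromov–Hausdorff–Prokhorov sense to a random compact metric space $\mathcal L_W$ that depends only on the Weyl group $W$. The same limit holds for random walk bridges, isotropic or not, in symmetric spaces and in Bruhat–Tits buildings. The space $\mathcal L_W$ is coded, through Pitman transforms, by the Brownian excursion of the Weyl chamber. In rank one it is the Brownian tree, in agreement with theorems of X. Chen and G. Miermont and of A. Stewart. In every higher rank it is a Jordan curve of Hausdorff dimension 2. The main step is to show that the radial part of the bridge determines all its mutual distances up to a logarithmic error.

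**Keywords** Brownian bridge · Symmetric space · Affine building · Scaling limit · Pitman transform · Weyl chamber

**Mathematics Subject Classification** 60B15 · 60F17 · 58J65 · 20E42

## 1 Introduction

Random walks on semisimple groups escape at linear speed, but they become diffusive when conditioned to return. P. Bougerol and T. Jeulin [6] showed that the distance to the origin of a long bridge in a rank one symmetric space or a regular tree converges, after rescaling, to the Brownian excursion. In higher rank this distance is replaced by a vector, the radial part, whose limit is a Brownian process in the Weyl chamber. We refer to Bougerol and Jeulin [7] for the Brownian bridge, to J-Ph. Anker, Bougerol and Jeulin [1] for the infinite Brownian loop, and to B. Schapira [18] for the infinite loop of the simple random walk on buildings of type $\widetilde A_r$.

The geometry of the whole range has been determined only in rank one. X. Chen and G. Miermont [10] proved that the range of the Brownian bridge in a rank one symmetric space converges to the Brownian tree, and A. Stewart [19] proved the same for regular trees. The proof in [10] rests on Gromov hyperbolicity, which fails as soon as the rank is two. To our knowledge, no candidate for the limit had been proposed in that case. In this paper we find the limit in every rank and show that it is universal.

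We work in one of two settings.

* **(A)** $G$ is a connected semisimple Lie group with finite centre and no compact factor, $K$ is a maximal compact subgroup, $X=G/K$ and $o=K$.
* **(B)** $G$ is the group of rational points of a connected, almost simple, isotropic group over a non-archimedean local field, which is simply connected or split. Here $X$ is its Bruhat–Tits building and $K$ is the stabiliser of a special vertex $o$. We choose $o$ so as to be in the standard case of Macdonald [15, Chapter V]. This is always possible, and it is automatic for split groups.

Let $\mathfrak a$ be the model flat, $\mathfrak a^+$ the closed Weyl chamber, $W$ the Weyl group and $q$ the number of its reflections. Set $D=\dim\mathfrak a+2q$. We denote the Cartan projection by $\kappa:G\to\mathfrak a^+$ and write $|g|=|\kappa(g)|$. The *vector distance* is $\vec d(g^{-1}o,h^{-1}o)=\kappa(hg^{-1})$. Its norm is the distance $d$ of $X$.

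Let $\xi_1,\xi_2,\dots$ be independent elements of $G$ with common density $f$. We set
$$L_k=\xi_k\cdots\xi_1,\qquad X_k=L_k^{-1}o,\qquad R_k=\vec d(o,X_k)=\kappa(L_k),$$
and we interpolate the *radial part* $R$ linearly. Our assumption **(H)** has three parts.

* $(\mathrm H_1)$ The density $f$ is continuous, and $e^{a|g|}f(g)$ is bounded for every $a$.
* $(\mathrm H_2)$ On any given compact set, $f^{*n}>0$ for all large $n$.
* $(\mathrm H_3)$ In case (A), there are $C,\gamma>0$ such that $|f(e^Yge^{Y'})-f(g)|\le C(\|Y\|+\|Y'\|)^\gamma$ for all $g\in G$ and all $Y,Y'$ in the Lie algebra.

Neither symmetry nor $K$-invariance is required. In case (B), all irreducible aperiodic isotropic walks on $Go$ with bounded jumps are covered.

The *bridge* $\mathbf P_n$ is the walk conditioned on $X_n=o$. Namely, under $\mathbf P_n$ the law of $(L_1,\dots,L_n)$ on $G^{n-1}\times K$ has density
$$Z_n^{-1}\prod_{k=1}^nf(g_kg_{k-1}^{-1}),\qquad\text{where } g_0=e\ \text{ and }\ Z_n=\int_Kf^{*n}(k)\,dk .$$

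To state the results we need the Pitman transforms of P. Biane, P. Bougerol and N. O'Connell [3]. For a simple root $\alpha$, let $\alpha^\vee=2\alpha/|\alpha|^2$. For a continuous path $h$ in $\mathfrak a$ with $h(0)=0$, set
$$\mathcal P_\alpha h(t)=h(t)-\Big(\min_{s\le t}\langle\alpha,h(s)\rangle\Big)\alpha^\vee .$$
Fix a reduced word $w_0=s_{\alpha_q}\cdots s_{\alpha_1}$ for the longest element of $W$, and let $\mathcal P=\mathcal P_{\alpha_q}\cdots\mathcal P_{\alpha_1}$. For $s\le t$ we define
$$\Lambda_h(s,t)=\mathcal P\big(h(s+\cdot)-h(s)\big)(t-s),\qquad d_h(s,t)=d_h(t,s)=|\Lambda_h(s,t)| .$$
In rank one this is the usual tree distance
$$d_h(s,t)=h(s)+h(t)-2\min_{[s,t]}h. \tag{1}$$

**Theorem 1.1.** *Assume (H). For every $a>0$ there is $C$ such that, for all large $n$,*
$$\mathbf P_n\Big(\max_{0\le j\le k\le n}\big|\vec d(X_j,X_k)-\Lambda_R(j,k)\big|>C\log n\Big)\le n^{-a}.$$

We next describe the limit. Let $\mathfrak u$ be a compact semisimple Lie algebra with Weyl group $W$, so that $\dim\mathfrak u=D$. We identify $\mathfrak a$ isometrically with a Cartan subalgebra. The adjoint orbit of $x\in\mathfrak u$ meets $\mathfrak a^+$ in a single point $\mathrm{rad}(x)$. The *excursion of the Weyl chamber* $(\mathbf e_t)_{t\in[0,1]}$ is the image under $\mathrm{rad}$ of a standard Brownian bridge in $\mathfrak u$. For $G=SL_N$, it is the spectrum of a traceless Hermitian Brownian bridge.

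We let $\mathcal L_W$ be the quotient of $[0,1]$ by $\{d_{\mathbf e}=0\}$. It is equipped with $d_{\mathbf e}$, pointed at the class of $0$, and carries the image of Lebesgue measure.

**Theorem 1.2.** *Almost surely $d_{\mathbf e}$ is a continuous pseudo-metric. The following limits hold in law for the pointed Gromov–Hausdorff–Prokhorov topology.*

*(i) In case (A), let $b_T$ be the Brownian bridge of duration $T$ from $o$ to $o$, and let $\mathbf m_T$ be its normalised occupation measure. Then*
$$\big(b_T([0,T]),\ T^{-1/2}d,\ o,\ \mathbf m_T\big)\xrightarrow[T\to\infty]{}\mathcal L_W .$$

*(ii) In case (A) or (B), assume (H) and that $W$ is irreducible. There is $\nu\in(0,\infty)$ such that, under $\mathbf P_n$,*
$$\Big(\{X_0,\dots,X_n\},\ (\nu n)^{-1/2}d,\ o,\ \tfrac1n\textstyle\sum_{k<n}\delta_{X_k}\Big)\xrightarrow[n\to\infty]{}\mathcal L_W .$$

*In both cases the rescaled vector distances converge jointly to $\Lambda_{\mathbf e}$, for the uniform topology.*

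When $W$ is reducible, the proof gives (ii) once the metric of each irreducible factor of $X$ is multiplied by a suitable constant. Our last result shows that the tree structure is special to rank one.

**Theorem 1.3.** *(i) If $u=|t-s|$, then $d_{\mathbf e}(s,t)$ is distributed as $\sqrt{u(1-u)}$ times the norm of a standard Gaussian vector in $\mathbb R^D$. Almost surely $\mathcal L_W$ has Hausdorff dimension 2.*

*(ii) If $\dim\mathfrak a\ge2$, then almost surely $\mathcal L_W$ is homeomorphic to a circle.*

*(iii) Almost surely $\mathcal L_W$ does not embed isometrically in a Hilbert space.*

Thus $\mathcal L_W$ has the two-point law of a Brownian bridge in $\mathbb R^D$, but it is a different space.

The proof of Theorem 1.1 starts from an idea of T. Duquesne, R. Khanfir, S. Lin and N. Torri [11]. They show that distances in the range of a tree-valued walk are given by the heights through (1), up to errors with geometric tails. They then pass to the limit at the level of pseudo-metrics on the time interval.

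In higher rank, heights are vectors and depend on the choice of a flag. The flags that differ from a given one in a single component form the boundary of a tree or of a rank one symmetric space, and we apply the idea of [11] there. It shows that resampling this component applies $\mathcal P_\alpha$ to the heights. Resampling distorts the relevant measure by at most a polynomial factor, which the geometric tails absorb, so the step can be repeated along a reduced word for $w_0$.

Bougerol and Jeulin [8] had met the transform $\mathcal P$ in the asymptotics of deterministic flows on complex symmetric spaces (see also [3]). Our spectral estimates follow the method of Bougerol's local limit theorem [5].

The proof also extends Schapira's theorem to all types of root systems and to general isotropic walks (Remark 5.2). Such an extension is among the open problems in J. Parkinson's survey [17]. We use the group throughout, so exotic buildings are not covered. Walks on discrete subgroups are not covered either.

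### Organization of the paper

Section 2 deals with Pitman transforms. Section 3 contains the geometric and spectral preliminaries. Theorem 1.1 is proved in Section 4, and Theorems 1.2 and 1.3 in Section 5. Constants $C$ depend on $G$ and $f$ and may change from line to line.

## 2 Pitman transforms and the excursion of the Weyl chamber.

Paths are continuous and start at $0$, and $\|\cdot\|$ is the uniform norm. We recall three facts from [3, Section 2]: $\mathcal P$ does not depend on the reduced word, $\mathcal Ph$ takes its values in $\mathfrak a^+$, and $\mathcal P\mathcal P_\alpha=\mathcal P$ for every simple root $\alpha$.

By definition, Pitman transforms fix $\mathfrak a^+$-valued paths and commute with scaling and stopping. Moreover
$$\|\mathcal P_\alpha h-\mathcal P_\alpha h'\|\le3\|h-h'\|,\qquad\|\Lambda_h-\Lambda_{h'}\|\le2\cdot3^q\|h-h'\| .\tag{2}$$
Comparing $h$ with $h$ stopped at time $t$, we get for $s\le t\le t'$
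$$|\Lambda_h(s,t')-\Lambda_h(s,t)|\le3^q\max_{[t,t']}|h-h(t)| .\tag{3}$$
The increments of $\mathcal P_\alpha h$ obey the same bound. The function $\Lambda_h$ is continuous.

**Lemma 2.1.** *For every path $h$, $\Lambda_{\mathcal Ph}=\Lambda_h$.*

**Proof.** It suffices to treat $h'=\mathcal P_\alpha h$. Since $\mathcal P=\mathcal P\mathcal P_\alpha$, we need only show that $h(s+\cdot)-h(s)$ and $h'(s+\cdot)-h'(s)$ have the same image under $\mathcal P_\alpha$. The components orthogonal to $\alpha$ agree.

Let $a=\langle\alpha,h\rangle$, $I_t=\min_{[0,t]}a$ and $a'=a-2I=\langle\alpha,h'\rangle$. We must check that (1) gives the same value for $a$ and $a'$. If $I_t=I_s$, then $a'-a$ is constant on $[s,t]$ and this is clear.

If $I_t<I_s$, then $\min_{[s,t]}a=I_t$. On $[s,t]$ we have $a'=(a-I)-I\ge-I_s$, with equality when $a$ first reaches $I_s$. Both values are therefore $a_s+a_t-2I_t$. ∎

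Let $B$ be a standard Brownian motion in $\mathfrak a$. We use the following generalisation of Pitman's theorem.

**Theorem 2.2** ([3, Section 5], [4, Theorem 5.5], and [12] for the radial description). *The process $\mathcal PB$ has the law of the image under $\mathrm{rad}$ of a standard Brownian motion in $\mathfrak u$. Given $(\mathcal PB(s))_{s\le t}$, the vector $B_t$ is distributed as the orthogonal projection on $\mathfrak a$ of a uniform point of the adjoint orbit of $\mathcal PB(t)$.*

Let $\varpi(\eta)=\prod_\beta\langle\beta,\eta\rangle$, where $\beta$ runs over the $q$ positive indivisible roots.

**Lemma 2.3.** *Let $t<1$ and let $F$ be a bounded measurable function of a path on $[0,t]$. Then*
$$\mathbf E[F(\mathbf e)]=\frac{\int_{\mathfrak a}\mathbf E\big[F(\mathcal PB)e^{i\langle\eta,B_t\rangle}\big]\,e^{-(1-t)|\eta|^2/2}\varpi(\eta)^2\,d\eta}{\int_{\mathfrak a}e^{-|\eta|^2/2}\varpi(\eta)^2\,d\eta}.$$

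**Proof.** Condition on $(\mathcal PB(s))_{s\le t}$ and put $x=\mathcal PB(t)$. By Theorem 2.2 and Weyl's integration formula, the factor multiplying $F(\mathcal PB)$ becomes
$$\frac{\int_{\mathfrak u}e^{i\langle y,x\rangle-(1-t)|y|^2/2}\,dy}{\int_{\mathfrak u}e^{-|y|^2/2}\,dy}=(1-t)^{-D/2}e^{-|x|^2/(2(1-t))}.$$
This is the density on $[0,t]$ of the Brownian bridge in $\mathfrak u$ with respect to Brownian motion. The first assertion of Theorem 2.2 concludes. ∎

## 3 Random walks on semisimple groups.

### 3.1 Definitions.

The facts recalled here are classical; see [2, 9, 13, 15], and [14] for the Lipschitz property of $\kappa$.

Let $P=ZN$ be a minimal parabolic subgroup, where $Z$ centralises a maximal split torus and $N$ is the unipotent radical. There is a homomorphism $\omega:Z\to\mathfrak a$ such that $z$ acts on the root space of $\beta$ with norm $e^{\langle\beta,\omega(z)\rangle+O(1)}$. Its image $\Gamma$ is $\mathfrak a$ in case (A) and a lattice in case (B). The vector $\kappa(z)$ is the point of $W\omega(z)$ lying in $\mathfrak a^+$. We extend $\omega$ to $P$ by making it trivial on $N$, and we let $\rho$ be half the sum of the positive roots, with multiplicities.

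We have $G=KP$. The space of *flags* is $\mathcal F=G/P$, with its $K$-invariant probability $dc$. The Iwasawa cocycle is defined by $\sigma(g,kP)=\omega(p)$ if $gk\in Kp$. One has
$$\sigma(gh,c)=\sigma(g,hc)+\sigma(h,c),\qquad|\sigma(g,c)|\le|g|,$$
$$|\kappa(gh)-\kappa(g)|\le|h|,\qquad|\kappa(hg)-\kappa(g)|\le|h| .\tag{4}$$
The *heights* of the walk relative to $c$ are $H^c_k=\sigma(L_k,c)$. We interpolate them linearly.

The spherical functions are
$$\varphi_\lambda(g)=\int_{\mathcal F}e^{\langle i\lambda-\rho,\sigma(g,c)\rangle}dc,\qquad\lambda\in\mathfrak a .$$
They satisfy $\varphi_{w\lambda}=\varphi_\lambda$ for $w\in W$. They depend only on the class of $\lambda$ in the dual group $\widehat\Gamma$, which is $\mathfrak a$ or a torus.

We use the inversion formula of Harish-Chandra and Macdonald ([13, Chapter IV], [15, Chapter V], [16]) in the following form. There is a continuous function $J\ge0$ on $\widehat\Gamma$, of at most polynomial growth, such that $J/\varpi^2$ has a positive limit at $0$ and
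$$\int_Ku(k)\,dk=\int_{\widehat\Gamma}\Big(\int_Gu\,\varphi_\lambda\,dg\Big)J(\lambda)\,d\lambda .\tag{5}$$
Here $u$ is any continuous function that decays as in $(\mathrm H_1)$ and for which the outer integral converges absolutely.

### 3.2 Panels.

Let $\alpha$ be a simple root and $P_\alpha\supset P$ the corresponding parabolic subgroup of semisimple rank one. An *$\alpha$-panel* is a fibre $\Pi$ of the map $G/P\to G/P_\alpha$. We write $m_\Pi$ for the conditional law of a uniform flag given that it lies in $\Pi$. Set $\delta=\langle\rho,\alpha^\vee\rangle$, which is a positive integer.

Through its Levi quotient, $P_\alpha$ acts on a space $\mathbb Y$, which is a rank one symmetric space in case (A) and a biregular tree in case (B). The boundary of $\mathbb Y$ is the panel $\Pi=P_\alpha/P$. The group $K\cap P_\alpha$ fixes a point $y_0$ and is transitive on $\Pi$, so $m_\Pi$ is the visual measure from $y_0$. We normalise the metric so that $z\in Z$ has translation length $|\langle\alpha,\omega(z)\rangle|$. Then $\mathbb Y$ has volume growth rate $\delta$, and in case (A) its curvature is at most $-1$.

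Let $\mathsf b_c$ be the Busemann function of $c\in\Pi$ that vanishes at $y_0$, and let $(\cdot|\cdot)_y$ be the Gromov product. We recall that
$$(c|y)_{y_0}=\tfrac12\big(d(y_0,y)-\mathsf b_c(y)\big),\qquad(c|c')_y=(c|c')_{y_0}+\tfrac12\big(\mathsf b_c(y)+\mathsf b_{c'}(y)\big)\ge0 .\tag{6}$$
The standard estimate for shadows reads
$$m_\Pi\big(\{c:(c|y)_{y_0}\ge t\}\big)\le Ce^{-\delta t},\qquad y\in\mathbb Y\cup\Pi .\tag{7}$$

For $g\in Kp$ with $p\in P_\alpha$, set $\mathtt y(g)=p^{-1}y_0$. For a general panel $kP_\alpha/P$ with $k\in K$, we transport these objects by $k$ and use $\mathtt y(gk)$ in place of $\mathtt y(g)$.

**Lemma 3.1.** *Let $c,c'$ belong to an $\alpha$-panel $\Pi$, and let $g,h\in G$.*

*(i) $\langle\alpha,\sigma(g,c)\rangle=\mathsf b_c(\mathtt y(g))$, and $\sigma(g,c')-\sigma(g,c)=\frac12(\mathsf b_{c'}-\mathsf b_c)(\mathtt y(g))\,\alpha^\vee$.*

*(ii) $d(\mathtt y(g),\mathtt y(hg))\le|\alpha||h|$.*

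*(iii) If $c\ne c'$, then $|(\mathsf b_{c'}-\mathsf b_c)(y)-(\mathsf b_{c'}-\mathsf b_c)(y')|\le2e^{d(y,y')-(c|c')_y}$ for all $y,y'\in\mathbb Y$.*

*(iv) $\int_\Pi e^{-\langle\rho,\sigma(g,c'')\rangle}m_\Pi(dc'')\le C(1+|g|)\,e^{-\langle\rho,\sigma(g,c)\rangle}$.*

**Proof.** We may take $\Pi=P_\alpha/P$ and, for (i), $g\in P_\alpha$. Write $c=k_0P$ and $gk_0=kzu$ with $k_0,k\in K\cap P_\alpha$, $z\in Z$ and $u\in N$. Since $N$ preserves the horospheres centred at the flag $P$,
$$\mathsf b_c(g^{-1}y_0)=\mathsf b_P(u^{-1}z^{-1}y_0)=\langle\alpha,\omega(z)\rangle .$$
The component of $\omega$ orthogonal to $\alpha$ extends to a homomorphism on $P_\alpha$, which vanishes on compact subgroups. Hence that component of $\sigma(g,c)$ does not depend on $c\in\Pi$. This proves (i).

Geodesics of $\mathbb Y$ extend to the boundary, so $d(y,y')=\max_c|\mathsf b_c(y)-\mathsf b_c(y')|$. Then (ii) follows from (i) and (4).

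For (iii), we claim that the slope of $\mathsf b_{c'}-\mathsf b_c$ at a point $x$ is at most $2e^{-(c|c')_x}$. In a tree, the slope is at most 2 on the line joining $c$ to $c'$ and vanishes elsewhere. In case (A) it equals $2\sin(\theta/2)$, where $\theta$ is the angle at $x$ between $c$ and $c'$. Comparison with the hyperbolic plane gives $\sin(\theta/2)\le e^{-(c|c')_x}$. Since $x\mapsto(c|c')_x$ is 1-Lipschitz, integrating from $y$ to $y'$ gives (iii).

For (iv), let $y=\mathtt y(g)$. By (i), (6) and $\mathsf b_c(y)\le d(y_0,y)$,
$$\langle\rho,\sigma(g,c)-\sigma(g,c'')\rangle=\tfrac\delta2(\mathsf b_c-\mathsf b_{c''})(y)\le\delta\,(c''|y)_{y_0}.$$
The last Gromov product is at most $d(y_0,y)\le|\alpha||g|$. So (7) gives $\int e^{\delta(c''|y)_{y_0}}m_\Pi(dc'')\le C(1+|g|)$. ∎

### 3.3 Estimates.

We assume (H) from now on. On $C(\mathcal F)$ we define
$$T_\lambda\phi(c)=\mathbf E\big[e^{\langle i\lambda-\rho,\sigma(\xi_1,c)\rangle}\phi(\xi_1c)\big].$$
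By the cocycle relation, $T_\lambda^k$ is given by the same formula with $L_k$ in place of $\xi_1$. Write Haar measure as $dk\,dp$, where $dp$ is a right Haar measure on $P$. Then
$$T_\lambda\phi(k_0P)=\int_Kt_\lambda(k_0,k)\phi(kP)\,dk,\qquad t_\lambda(k_0,k)=\int_Pf(kpk_0^{-1})e^{\langle i\lambda-\rho,\omega(p)\rangle}dp .\tag{8}$$
Balls in $G$ grow at most exponentially. By $(\mathrm H_1)$ the kernel is therefore continuous, and the $T_\lambda$ form an analytic family of compact operators.

By $(\mathrm H_2)$, large powers of $T_0$ have positive kernels. The Perron–Frobenius theorem gives $r>0$, a continuous function $\psi>0$ with $\int\psi\,dc=1$, and a measure $\psi^*$ with full support, such that $T_0\psi=r\psi$ and $r^{-k}T_0^k\phi\to\psi^*(\phi)\psi$. The convergence is exponentially fast in operator norm. Since $t_0$ is bounded, there is $C_0\geq 1$ such that
$$T_0^k1\le C_0r^k\quad(k\ge0),\qquad T_0^k\phi\le C_0r^k\int\phi\,dc\quad(k\ge1,\ \phi\ge0).\tag{9}$$

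We introduce the finite measures
$$\mathbf Q^c_n=r^{-n}e^{-\langle\rho,H^c_n\rangle}\cdot\mathbf P,\qquad\mathbf Q_n=dc\,\mathbf Q_n^c ,$$
for $(\xi_1,\dots,\xi_n)$ and $(c,\xi_1,\dots,\xi_n)$ respectively. Their masses are at most $C_0$. The measures $\psi(L_nc)\cdot\mathbf Q_n$ are consistent probabilities, and they define a law $\widetilde{\mathbf P}$.

**Lemma 3.2.** *There is a positive definite $W$-invariant quadratic form $Q$ on $\mathfrak a$ with the following properties.*

*(i) Under $\widetilde{\mathbf P}$, $(n^{-1/2}H^c_{nt})_{t\ge0}$ converges in law to a centred Brownian motion with covariance form $Q$.*

*(ii) If $k/n\to u>0$, then $r^{-k}T^k_{\eta/\sqrt n}1\to\psi^*(1)e^{-uQ(\eta)/2}\psi$ uniformly on $\mathcal F$.*

*(iii) For some $\varepsilon>0$, $\|T_\lambda^k\|\le Cr^ke^{-\varepsilon k|\lambda|^2}$ whenever $|\lambda|\le\varepsilon$. The integral of $r^{-k}\|T_\lambda^k\|J(\lambda)$ over the rest of $\widehat\Gamma$ is exponentially small as $k\to\infty$.*

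**Proof.** For small $\lambda$, perturbation theory gives a simple leading eigenvalue $r(\lambda)$ of $T_\lambda$. This eigenvalue and its projection are analytic in $\lambda$, and the spectral gap is uniform. The ratios of consecutive terms of
$$\int T_\lambda^k1\,dc=\mathbf E[\varphi_\lambda(L_k)]$$
converge to $r(\lambda)$. So $r(\lambda)$ is $W$-invariant, and its gradient at $0$ vanishes.

Under $\widetilde{\mathbf P}$, $(L_kc)_k$ is a uniformly ergodic Markov chain with invariant law $\psi\cdot\psi^*$. The gradient of $r(\lambda)$ at $0$ equals $ir$ times the stationary mean increment of $H^c$, so this mean is zero. Solving the Poisson equation, we get a continuous $\chi:\mathcal F\to\mathfrak a$ such that $H_k^c+\chi(L_kc)$ is a martingale. Its increments have bounded conditional moments of every order, and their conditional covariance is a continuous function of $L_kc$. The martingale invariance principle gives (i), where $Q$ is the stationary covariance.

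Suppose that $Q(\eta)=0$. By continuity, $\langle\eta,\sigma(g,c)+\chi(gc)-\chi(c)\rangle=0$ for all $c$ whenever $f(g)>0$. By the cocycle relation and $(\mathrm H_2)$, this holds for all $g$. Taking $c=P$ and $g\in Z$ gives $\eta=0$. Thus $Q$ is positive definite.

Next,
$$\widetilde{\mathbf E}\big[e^{i\langle\eta,H_n^c\rangle/\sqrt n}\big]=r^{-n}\int T^n_{\eta/\sqrt n}\psi\,dc=\big(r(\eta/\sqrt n)/r\big)^n+o(1).$$
Comparing with (i), we get $r(\lambda)=r\exp(-Q(\lambda)/2+o(|\lambda|^2))$. This gives the $W$-invariance of $Q$, assertion (ii), and the first part of (iii).

We now show that $T_\lambda$ has spectral radius less than $r$ when $\lambda\ne0$ in $\widehat\Gamma$. Otherwise, by compactness, $T_\lambda\phi=re^{i\theta}\phi$ for some $\phi\neq0$. Then $r|\phi|\le T_0|\phi|$, and integration against $\psi^*$ shows that equality holds. We may therefore take $|\phi|=\psi$. Equality in the triangle inequality yields
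$$e^{i\langle\lambda,\sigma(g,c)\rangle}\frac{\phi(gc)}{\psi(gc)}=e^{ik\theta}\frac{\phi(c)}{\psi(c)}\qquad\text{whenever }f^{*k}(g)>0 .$$
With $c=P$ and $g=z\in Z$, we get $e^{i\langle\lambda,\omega(z)\rangle}=e^{ik\theta}$ for all large $k$. Both sides then equal 1, so $\lambda=0$ in $\widehat\Gamma$, a contradiction. Consequently $r^{-k}\|T_\lambda^k\|$ decays exponentially, uniformly on compact subsets of $\widehat\Gamma\setminus\{0\}$. This completes case (B).

In case (A), let $|\lambda|$ be large and $Y=\pi\lambda/|\lambda|^2$. Substitute $pe^Y$ for $p$ in (8), which changes the sign of the oscillating factor, and average the two expressions for $t_\lambda$. By $(\mathrm H_1)$ and $(\mathrm H_3)$, for every $a$ the two values of $f$ differ by at most $C_a|Y|^{\gamma/2}e^{-a|p|}$. Hence $\|T_\lambda\|\le C|\lambda|^{-\gamma/2}$, where we may assume $\gamma\le1$. As $J$ grows polynomially, (iii) follows. ∎

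**Proposition 3.3.** *There is $A>0$ with the following property. Let $t\in[0,1)$ and $m=\lceil tn\rceil$, and let $F_n$ be uniformly bounded measurable functions of $(\xi_1,\dots,\xi_m)$. Then*
$$n^{D/2}r^{-n}Z_n\mathbf E_n[F_n]=A\int_{\mathfrak a}\widetilde{\mathbf E}\big[F_ne^{i\langle\eta,H_m^c\rangle/\sqrt n}\big]e^{-(1-t)Q(\eta)/2}\varpi(\eta)^2d\eta+o(1).$$
*In particular, $n^{D/2}r^{-n}Z_n$ has a positive finite limit.*

**Proof.** Apply (5) to $u(g)=\mathbf E[F_nf^{*(n-m)}(gL_m^{-1})]$. We get
$$Z_n\mathbf E_n[F_n]=\int_{\widehat\Gamma}\mathbf E[F_n\varphi_\lambda(L_n)]J(\lambda)\,d\lambda=r^m\int_{\widehat\Gamma}\mathbf Q_m\big[F_ne^{i\langle\lambda,H_m^c\rangle}\,T_\lambda^{n-m}1(L_mc)\big]J(\lambda)\,d\lambda .\tag{10}$$
By Lemma 3.2 (iii), this integral converges absolutely for large $n$, and the part outside $\{|\lambda|\le\varepsilon\}$ is negligible. In the remaining part put $\lambda=\eta/\sqrt n$. The measure $J(\lambda)d\lambda$ becomes a constant times $n^{-D/2}(1+o(1))\varpi(\eta)^2d\eta$. We conclude by Lemma 3.2 (ii) and dominated convergence, since the factor $\psi(L_mc)$ turns $\mathbf Q_m$ into $\widetilde{\mathbf P}$. ∎

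## 4 Distances in terms of heights.

In this section $n\ge1$ and $\ell\ge\log(n+2)$, and uniform norms are taken on $[0,n]$. Let $E=\{\max_{k\le n}|\xi_k|\le\ell\}$. By (9) and $(\mathrm H_1)$, for every flag $c$,
$$\mathbf Q_n^c(\text{not }E)\le nC_0^2r^{-1}\,\mathbf E\big[e^{|\rho||\xi_1|};\,|\xi_1|>\ell\big]\le Cne^{-\ell}.\tag{11}$$
On $E$, the heights, the radial part and their Pitman transforms move by at most $C\ell$ in unit time. It is therefore enough to compare them at integer times.

### 4.1 Changing the flag within a panel.

The next lemma is our version of the height formula of [11].

**Lemma 4.1.** *Let $c,c'$ lie in the same $\alpha$-panel and satisfy $(c|c')_{y_0}\le\ell$. Then*
$$\mathbf Q_n^c\big(E\cap\{\|H^{c'}-\mathcal P_\alpha H^c\|>C\ell\}\big)\le Cn^2e^{-\ell}.$$

**Proof.** Put $y_k=\mathtt y(L_k)$ and
$$a_k=\mathsf b_c(y_k),\qquad x_k=\tfrac12(\mathsf b_{c'}-\mathsf b_c)(y_k),\qquad\zeta_k=(c|c')_{y_k}.$$
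In a tree, $x_k$ locates the projection of $y_k$ on the line joining $c$ to $c'$, and $\zeta_k$ is the distance from $y_k$ to that line. By Lemma 3.1 (i) and (6),
$$a_k=\langle\alpha,H_k^c\rangle,\qquad H^{c'}_k=H^c_k+x_k\alpha^\vee,\qquad\zeta_k=\zeta_0+a_k+x_k\ge0 .\tag{12}$$
We must therefore show that $|x_k+\min_{j\le k}a_j|\le C\ell$.

We first show that $x$ is almost nondecreasing. For $j<k$,
$$e^{-\langle\rho,H_n^c\rangle}e^{-\delta(x_k-x_j)}=e^{-\langle\rho,H_j^c\rangle}\;e^{-\langle\rho,H_k^{c'}-H_j^{c'}\rangle}\;e^{-\langle\rho,H_n^c-H_k^c\rangle}.$$
Condition at time $k$, then at time $j$, and use the first bound in (9) three times. This gives $\mathbf Q_n^c[e^{-\delta(x_k-x_j)}]\le C_0^3$. Since $\delta\ge1$, Markov's inequality shows that outside a set of measure $C_0^3n^2e^{-\ell}$,
$$x_k\ge x_j-\ell\qquad\text{for all }0\le j\le k\le n .\tag{13}$$

We now argue deterministically, assuming $E$ and (13). By (12), $x_k\ge x_j-\ell\ge-a_j-2\ell$ for all $j\le k$. This is the required lower bound on $x_k$.

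For the upper bound, let $j$ be the last time in $\{0,\dots,k\}$ at which $\zeta_j\le(1+|\alpha|)\ell$. It exists because $\zeta_0\le\ell$. For $j<i\le k$, Lemma 3.1 (ii) and (iii) give
$$|x_i-x_{i-1}|\le e^{|\alpha|\ell-\zeta_i}\le e^{-\ell}\le1/n .$$
Hence $x_k\le x_j+1\le-a_j+(1+|\alpha|)\ell+1$, which completes the proof. ∎

### 4.2 Heights and the radial part.

Heights that stay near the chamber are close to the radial part. This fact is deterministic.

**Lemma 4.2.** *Suppose that $E$ holds and that $H_k^c$ is within distance $\ell$ of $\mathfrak a^+$ for all $k\le n$. Then $\|R-H^c\|\le C\ell$.*

**Proof.** Write $c=k_0P$ and $L_jk_0=k_jz_ju_j\in KZN$, with $z_0=u_0=e$. Thus $\omega(z_j)=H_j^c$. Let $v_j=z_{j-1}u_ju_{j-1}^{-1}z_{j-1}^{-1}\in N$. Then $k_j^{-1}\xi_jk_{j-1}=z_jz_{j-1}^{-1}v_j$, and $|z_jz_{j-1}^{-1}|=|H_j^c-H_{j-1}^c|\le\ell$. So $|v_j|\le2\ell$.

We pass to the adjoint representation on the Lie algebra $\mathfrak g$. Up to multiplicative and additive constants, $\log\|\mathrm{Ad}\,g\|$ is comparable to $|g|$. Each nonzero block of $\mathrm{Ad}\,v_j-\mathrm{Id}$ raises the weight by a nonzero sum $\beta$ of positive roots. Conjugation by $z_{j-1}^{-1}$ multiplies the norm of this block by at most $Ce^{-\langle\beta,H^c_{j-1}\rangle}\le e^{C\ell}$. Therefore
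$$\mathrm{Ad}(u_ju_{j-1}^{-1})=\mathrm{Id}+M_j,\qquad\|M_j\|\le e^{C\ell},$$
and any product of $\dim\mathfrak g$ of the $M_j$ vanishes.

Expanding the product gives $\|\mathrm{Ad}\,u_j\|\le(1+ne^{C\ell})^{\dim\mathfrak g}$, so $|u_j|\le C\ell$. By (4), $|R_j-\kappa(z_j)|\le C\ell$. Finally, the map sending a vector to the point of its $W$-orbit in $\mathfrak a^+$ is 1-Lipschitz, so $|\kappa(z_j)-H_j^c|\le2\ell$. ∎

**Proposition 4.3.** *We have $\ \mathbf Q_n\big(\|R-\mathcal PH^c\|>C\ell\big)\le C(n\ell)^{q+1}e^{-\ell}$.*

**Proof.** Under $\mathbf P$, let $c_0,\dots,c_q$ be flags independent of the walk, chosen as follows. The flag $c_0$ is uniform. Given $c_0,\dots,c_{i-1}$, the flag $c_i$ has law $m_\Pi$, where $\Pi$ is the $\alpha_i$-panel of $c_{i-1}$. Each $c_i$ is then uniform and each pair $(c_{i-1},c_i)$ is exchangeable. Hence, given $c_i,\dots,c_q$, the flag $c_{i-1}$ has law $m_\Pi$ on the $\alpha_i$-panel of $c_i$.

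Let $w_i=r^{-n}e^{-\langle\rho,H_n^{c_i}\rangle}$. Under $w_0\cdot\mathbf P$, the pair formed by $c_0$ and the walk is distributed according to $\mathbf Q_n$. With the constant of Lemma 4.1, set
$$A_i=E\cap\big\{\|H^{c_i}-\mathcal P_{\alpha_i}H^{c_{i-1}}\|>C\ell\big\}.$$
This event does not involve $c_0,\dots,c_{i-2}$. We integrate these flags out in that order, using Lemma 3.1 (iv) and the bound $|L_n|\le n\ell$ on $E$. This gives
$$\mathbf E[w_0\mathbf 1_{A_i}]\le(Cn\ell)^{i-1}\,\mathbf E[w_{i-1}\mathbf 1_{A_i}].$$
In the last expectation, condition on $(c_{i-1},c_i)$. By (7) and (9), the pairs whose Gromov product exceeds $\ell$ contribute at most $Ce^{-\ell}$. By Lemma 4.1, the others contribute at most $Cn^2e^{-\ell}$.

Together with (11), this shows that outside a set of $w_0\cdot\mathbf P$-measure $C(n\ell)^{q+1}e^{-\ell}$, the event $E$ holds and no $A_i$ does. In that case (2) gives $\|H^{c_q}-\mathcal PH^{c_0}\|\le C\ell$. Since $\mathcal PH^{c_0}$ lies in $\mathfrak a^+$, Lemma 4.2 applies to $c_q$, with $C\ell$ in place of $\ell$. So $\|R-H^{c_q}\|\le C\ell$, and the result follows. ∎

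### 4.3 Proof of Theorem 1.1.

Set
$$\Delta_n=\max_{0\le j\le k\le n}\big|\kappa(L_kL_j^{-1})-\Lambda_R(j,k)\big| .$$
Fix $j<n$. By the second bound in (9), the image of $\mathbf Q_n$ under
$$(c,\xi_1,\dots,\xi_n)\longmapsto(L_jc,\xi_{j+1},\dots,\xi_n)$$
is at most $C_0\mathbf Q_{n-j}$. The heights of the shifted walk are $H^c_{j+\cdot}-H^c_j$.

We apply Proposition 4.3 for each $j$, and we use (11). Outside a set of $\mathbf Q_n$-measure $C(n\ell)^{q+2}e^{-\ell}$, the event $E$ holds and
$$\|R-\mathcal PH^c\|\le C\ell,\qquad\max_{j\le k}\big|\kappa(L_kL_j^{-1})-\Lambda_{H^c}(j,k)\big|\le C\ell .$$
By Lemma 2.1, $\Lambda_{H^c}=\Lambda_{\mathcal PH^c}$. So (2) gives $\Delta_n\le C\ell$ there. Let $\mathcal B_n$ be the event that $\Delta_n>C\ell$ or that $E$ fails. It does not involve $c$, and integrating over $c$ gives
$$r^{-n}\mathbf E\big[\varphi_0(L_n);\mathcal B_n\big]\le C(n\ell)^{q+2}e^{-\ell}.\tag{14}$$

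Under $\mathbf P_n$, the first $n-1$ steps have density $Z_n^{-1}\int_Kf(kL_{n-1}^{-1})dk$ with respect to $\mathbf P$. Since $\varphi_0(g)\ge e^{-|\rho||g|}$, assumption $(\mathrm H_1)$ and Proposition 3.3 bound this density by
$$Cn^{D/2}r^{-n}e^{-|L_{n-1}|}\varphi_0(L_{n-1}).$$
Moreover $|\xi_n|=|L_{n-1}|$ under $\mathbf P_n$. By (14) and (9),
$$\mathbf P_n\big(\mathcal B_{n-1}\cup\{|\xi_n|>\ell\}\big)\le Cn^{D/2}(n\ell)^{q+2}e^{-\ell}.\tag{15}$$
Finally, (3) and (4) give $\Delta_n\le\Delta_{n-1}+C|\xi_n|$. Taking for $\ell$ a large multiple of $\log n$ proves the theorem. ∎

By (15), all jumps of the bridge are also $O(\log n)$ with probability tending to one.

## 5 Scaling limit of the range.

### 5.1 Invariance principle for the radial part.

We assume here that $Q=\nu|\cdot|^2$. By $W$-invariance, this holds whenever $W$ is irreducible. Set $R^{(n)}_t=(\nu n)^{-1/2}R_{nt}$.

**Proposition 5.1.** *Under $\widetilde{\mathbf P}$, $R^{(n)}$ converges in law to $\mathcal PB$. Under $\mathbf P_n$, it converges in law to $\mathbf e$ in $C([0,1],\mathfrak a)$.*

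**Proof.** On the first $m$ steps we have $\widetilde{\mathbf P}\le\|\psi\|\,\mathbf Q_m$. Lemma 3.2 (i), Proposition 4.3 and (2) therefore show that, under $\widetilde{\mathbf P}$,
$$\big((\nu n)^{-1/2}H^c_{n\cdot},\ R^{(n)}\big)\longrightarrow(B,\mathcal PB)$$
in law, uniformly on compact time intervals.

Let $t<1$ and let $F$ be a bounded continuous function on $C([0,t],\mathfrak a)$. Apply Proposition 3.3 to $F_n=F(R^{(n)})$ and to $F_n=1$, and take the ratio. By dominated convergence and Lemma 2.3, $\mathbf E_n[F(R^{(n)})]\to\mathbf E[F(\mathbf e)]$.

It remains to prove tightness near time 1. Since $G$ is unimodular, $(L_{n-k}L_n^{-1})_{k\le n}$ is the bridge associated with the density $g\mapsto f(g^{-1})$, which also satisfies (H). Its radial part is $(R_{n-k})_{k\le n}$. So $R^{(n)}$ is tight on $[1/3,1]$ as well as on $[0,2/3]$. ∎

**Remark 5.2.** If $f$ is $K$-bi-invariant, then $\psi=1$. The walk under $\widetilde{\mathbf P}$ is then the Doob transform by $\varphi_0$, that is, the infinite loop of [1, 18]. The first assertion of Proposition 5.1 thus extends the main theorem of [18] to all buildings in (B) and all isotropic walks satisfying (H).

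### 5.2 Proof of Theorem 1.2.

**Random walks.** By Proposition 5.1 and (2), $\Lambda_{R^{(n)}}\to\Lambda_{\mathbf e}$ in law for the uniform topology. By Theorem 1.1, the same holds for $(\nu n)^{-1/2}\vec d(X_{\lfloor ns\rfloor},X_{\lfloor nt\rfloor})$.

Join consecutive points of the walk by geodesics of $X$, and set
$$\mathbf d_n(s,t)=(\nu n)^{-1/2}d(X_{ns},X_{nt}).$$
The jumps are $O(\log n)$, so $\mathbf d_n\to d_{\mathbf e}$ in law in $C([0,1]^2,\mathbb R)$. Pseudo-metrics form a closed subset of this space, so $d_{\mathbf e}$ is almost surely one.

By [11, Proposition 4.14], the pointed measured spaces induced by two continuous pseudo-metrics $\mathbf d,\mathbf d'$ on $[0,1]$ are at Gromov–Hausdorff–Prokhorov distance at most $\frac32\|\mathbf d-\mathbf d'\|$. The interpolated range therefore converges to $\mathcal L_W$. Its distance to the discrete range is $O(n^{-1/2}\log n)$ with probability tending to one. This proves (ii).

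**The Brownian bridge.** Let $p_t$ be the heat kernel of $\frac12\Delta$ on $X$, and take $f(g)=p_1(o,go)$. This function is positive and symmetric, has a bounded gradient and has Gaussian decay, so (H) holds. Here $T_\lambda1=e^{-(|\lambda|^2+|\rho|^2)/2}$. Thus $Q=|\cdot|^2$, whether or not $W$ is irreducible.

Let $n=\lfloor T\rfloor$. Observed at times $0,1,\dots,n-1,T$, the process $b_T$ is a bridge whose last step uses $p_{T-n+1}$ in place of $p_1$. The kernels $p_u$, $u\in[1,2]$, satisfy $(\mathrm H_1)$ uniformly. In (10), the change multiplies the integrand by $e^{-(T-n)(|\lambda|^2+|\rho|^2)/2}$. Hence Proposition 3.3 holds with $r^T$ in place of $r^n$. The proofs of Theorem 1.1 and of the radial convergence on $[0,t]$, $t<1$, are then unchanged.

We next control the path between integer times. As in [10], the law of $(d(b_T(s),b_T(t)))_{s,t}$ is invariant under rotations of time modulo $T$. Indeed, along any subdivision the steps may be taken independent and conditioned to have product $e$. By unimodularity, this conditioning is invariant under cyclic permutations.

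On $[0,1]$, the density of $b_T$ with respect to Brownian motion is at most
$$\frac{\sup_xp_{T-1}(x,o)}{p_T(o,o)}=\frac{p_{T-1}(o,o)}{p_T(o,o)}\le C .$$
The maximal displacement of Brownian motion in unit time has Gaussian tails. By rotation invariance and a union bound, with probability tending to one $b_T$ moves by $O(\log T)$ on every unit interval.

Tightness of the radial part near time 1 follows from time reversal. The argument given for random walks now proves (i). ∎

### 5.3 Proof of Theorem 1.3.

(i) Rotation invariance passes to the limit. So $d_{\mathbf e}(s,t)$ has the law of $d_{\mathbf e}(0,u)=|\mathbf e_u|$, which is the norm of a Brownian bridge in $\mathbb R^D$ at time $u$.

The map $\mathrm{rad}$ is 1-Lipschitz. By (3), for each $\beta<1/2$ there is almost surely a finite $M$ such that
$$d_{\mathbf e}(s,t)\le M|t-s|^\beta\qquad\text{for all }s,t .\tag{16}$$
So the dimension is at most 2. For $a<2$, the two-point law and $D\ge3$ give $\mathbf E\iint d_{\mathbf e}(s,t)^{-a}\,ds\,dt<\infty$. By the energy criterion, the dimension is at least 2.

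(ii) If $\dim\mathfrak a\ge2$, then $D\ge6$. Fix $\varepsilon>0$ and suppose that $d_{\mathbf e}(s,t)=0$ for some $s,t$ with $\varepsilon\le t-s\le1-\varepsilon$. By (16), for all large $m$ there are integers $i,j\in[0,m]$ such that
$$\varepsilon/2\le(j-i)/m\le1-\varepsilon/2\qquad\text{and}\qquad d_{\mathbf e}(i/m,j/m)\le m^{-2/5}.$$
By (i), such a pair exists with probability at most $C_\varepsilon m^{2-2D/5}$, which tends to 0.

So almost surely no two distinct times are identified, except $0$ and $1$, for which $d_{\mathbf e}(0,1)=|\mathbf e_1|=0$. The projection $\mathbb R/\mathbb Z\to\mathcal L_W$ is then a continuous bijection, hence a homeomorphism.

(iii) Any four points of a Hilbert space satisfy
$$d(x_0,x_1)^2+d(x_1,x_3)^2+d(x_0,x_3)^2\le3\sum_{i\in\{0,1,3\}}d(x_i,x_2)^2 .\tag{17}$$
Let $v=\rho/|\rho|$. It lies in the interior of $\mathfrak a^+$ and satisfies $w_0v=-v$. Let $h$ be the piecewise linear path with values $0,2v,v,2v$ at times $0,1,2,3$. It stays in $\mathfrak a^+$, so $d_h(0,1)=d_h(0,3)=2$ and $d_h(0,2)=1$. Clearly $d_h(2,3)=1$.

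After time 1, the path is a segment $-v$ followed by a segment $v$. Each successive $\mathcal P_\alpha$ keeps or reflects the first segment and translates the second. So $\mathcal P$ turns both segments into $v$, and we get $d_h(1,2)=1$ and $d_h(1,3)=2$. Thus $d_h$ violates (17), whose two sides equal 12 and 9.

By (2) and the support theorem, $d_B$ violates (17) at the times $2^{-k}(0,1,2,3)$ with positive probability. By scaling, this probability does not depend on $k$. By Blumenthal's zero-one law, the violation occurs almost surely for infinitely many $k$.

Now $d_{\mathcal PB}=d_B$ by Lemma 2.1. On $[0,1/2]$, the law of $\mathbf e$ is absolutely continuous with respect to that of $\mathcal PB$, by the proof of Lemma 2.3. So $d_{\mathbf e}$ violates (17) almost surely. ∎
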